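\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[bookmarks=true]{hyperref}
\hypersetup{colorlinks,citecolor=blue,linkcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand\Hy{\mathbb{H}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\fp{\mathfrak{p}}
\newcommand\sys{{\rm sys}}
\newcommand\vol{{\rm vol}}
\newcommand\diam{{\rm diam}}
\newcommand\Nfr{\mathcal{N}_{fr}}
\newcommand\Nr{{\rm Norm}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}
\title{Free subgroups of $3$-manifold groups via short graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Belolipetsky and D\'oria proved that every closed hyperbolic $3$-orbifold has a co-final tower of regular covers $M_i$ such that $\pi_1(M_i)$ is $k_i$-free, with $k_i$ at least a fixed positive power of $\vol(M_i)$. We give a short proof which needs no homology growth, minimal surfaces or $3$-manifold topology. It shows that a $k$-generated group of isometries of $\Hy^n$ is free if its non-trivial elements move every point by at least $10\log(48k)$. The argument extends to Gromov hyperbolic spaces, as conjectured by Gromov. We also show that the power of the volume can be chosen independently of the orbifold.
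\end{abstract}

\maketitle

\section{Introduction}

Consider a closed hyperbolic $3$-orbifold $M = \Hy^3/\Gamma$, where $\Gamma < \PSL_2(\C)$ is a cocompact lattice. A group is \emph{$k$-free} if all its $k$-generated subgroups are free, and its \emph{free rank} $\Nfr$ is the supremum of such $k$. A tower of covers of $M$ is \emph{co-final} if the corresponding nested subgroups of $\Gamma$ intersect trivially. The purpose of this note is to give a simple proof of the main theorem of Belolipetsky and D\'oria \cite{BD}.

\begin{theorem}\label{thm1}
For every closed hyperbolic $3$-orbifold $M$ there are a constant $C = C(M) > 0$ and a co-final tower of finite regular manifold covers $M_i \to M$ with
$$\Nfr(\pi_1(M_i)) \ge \vol(M_i)^C.$$
\end{theorem}

The proof in \cite{BD} combines a logarithmic lower bound for the systole of congruence covers with three substantial results. These are the Calegari--Emerton theorem on homology growth in $p$-adic analytic towers \cite{CE}, Belolipetsky's bound for the genus of surface subgroups \cite{Bel}, which rests on minimal surfaces and systolic inequalities, and the freeness criterion of Baumslag--Shalen and Shalen--Wagreich \cite{BSh, SW}. We show directly that the systole bound alone is enough. The \emph{minimal displacement} of a group $H$ of isometries is the infimum of $d(x,gx)$ over all points $x$ and all $g \in H\setminus\{1\}$.

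\begin{theorem}\label{thm2}
A $k$-generated group of isometries of $\Hy^n$ with minimal displacement at least $10\log(48k)$ is free. Hence every closed hyperbolic manifold $M$, with shortest closed geodesic of length $\sys_1(M)$, satisfies
$$\Nfr(\pi_1(M)) \ge \big\lfloor \tfrac1{48}\, e^{\sys_1(M)/10} \big\rfloor.$$
\end{theorem}

The idea is to represent the group by a graph of almost minimal length. If the group is freely indecomposable, this graph has no long edges. A graph with short edges and few orbits of vertices, on the other hand, has more than one end. Both facts follow from one estimate for broken geodesics, Lemma~\ref{lem:path}. The only substantial group theory used is the classical theorems of Grushko and Stallings.

An exponential bound of this kind was stated by Gromov in \cite[Section~5.3.A]{Gr87} and posed as a conjecture in \cite[Section~2.4]{Gr09}, where a bound of order $r/\log r$ in the systole $r$ is obtained. That large displacement forces freeness was also proved by Arzhantseva \cite{Arz} and Kapovich--Weidmann \cite{KW}, and by Avramidi--Delzant \cite{AD} for displacement of order $k\log k$. Exponential bounds for special towers of $3$-manifolds were proved in \cite{Bel, BD}. We have not found the general case in the literature.

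Several of our tools are borrowed. Carrier graphs of minimal length were used by White \cite{Wh} and Biringer--Souto \cite{BS}, and the move which shortens them is a standard folding move (compare \cite{Arz} and \cite[Section~2]{LM}). Counting orbits along a path by means of Gromov's chain inequality has a precedent in \cite[Section~3]{AD}, and the conclusion of Lemma~\ref{lem:path} is a form of Manning's bottleneck property \cite{Man}. The new point is the induction in that lemma, which loses only $\log k$, together with its use for excluding long edges.

Section~\ref{sec:prelim} constructs the tower and collects standard facts. Section~\ref{sec3} proves Theorems~\ref{thm1} and~\ref{thm2}. Section~\ref{sec4}, which is not needed for these proofs, contains two complements. The first is Gromov's conjecture for general hyperbolic spaces, and the second answers Question~1 of \cite{BD}.

\begin{theorem}\label{thm3}
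Let $\delta>0$. A $k$-generated group acting by isometries on a geodesic $\delta$-hyperbolic space with minimal displacement at least $20\,\delta\log_2(48k)$ is free.
\end{theorem}

\begin{theorem}\label{thm4}
Theorem~\ref{thm1} holds with $C = 1/100$ for every $M$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

We begin with the tower. The argument is the usual one for congruence subgroups, due to Margulis \cite{Mar} (see also \cite[Section~3.C.6]{Gr96}). Passing to rational matrices makes the height estimates of \cite{BD} unnecessary.

\begin{lemma}\label{lem:tower}
A closed hyperbolic $3$-orbifold $M = \Hy^3/\Gamma$ has a co-final tower of finite regular manifold covers $M_i$ such that $\sys_1(M_i) \ge c\log\vol(M_i)$, with $c = c(M) > 0$.
\end{lemma}

\begin{proof}
By rigidity, $\Gamma$ is conjugate into $\PSL_2(E)$ for a number field $E$ \cite[Sections~3.1--3.2]{MR}. The action by conjugation on the $\Q$-vector space $M_2(E)$ embeds $\Gamma$ in $\GL_N(\Q)$, with $N = 4[E:\Q]$. Let $S$ be a finite symmetric generating set, $q$ a common denominator of the entries of its elements, and $p$ a prime not dividing $q$. Then $\Gamma < \GL_N(\Z[1/q])$, and we let $\Gamma_i$ be the kernel of reduction modulo $p^i$. These normal subgroups are nested, intersect trivially, and have index at most $p^{N^2 i}$.

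Let $\gamma \in \Gamma_i\setminus\{1\}$ have word length $\ell$. Then $q^\ell(\gamma - I)$ is a non-zero integer matrix divisible by $p^i$. Its operator norm is at most $2A^\ell$, where $A = q\max_{s\in S}\|s\|$, so $p^i \le 2A^\ell$. Fix $o\in\Hy^3$. By the Milnor--Schwarz lemma the orbit map $\gamma\mapsto\gamma o$ is a quasi-isometry, so $d(o,\gamma o) \ge c_1 i - c_2$ with constants $c_1, c_2 > 0$ independent of $i$ and $\gamma$. Every point of $\Hy^3$ lies within $\diam(M)$ of $\Gamma o$, and $\Gamma_i$ is normal. Hence the minimal displacement of $\Gamma_i$ is at least $c_1 i - c_2 - 2\,\diam(M)$.

Thus for large $i$ the quotient $M_i = \Hy^3/\Gamma_i$ is a manifold with $\sys_1(M_i) \ge c_1 i/2$, while $\vol(M_i) \le p^{N^2 i}\vol(M)$. It remains to discard finitely many terms.
\end{proof}

Next we recall some metric geometry. Given a base point $o$, write $|x| = d(o,x)$ and $(x|y) = (x|y)_o = \frac12(|x|+|y|-d(x,y))$. A geodesic space is \emph{$\delta$-hyperbolic} if
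$$(x|y)_o \ge \min\{(x|z)_o,\ (z|y)_o\} - \delta$$
for all $o,x,y,z$. The space $\Hy^n$ has this property with $\delta = \log 2$ \cite[Theorems~4.2 and~5.1]{NS}. Repeated bisection gives Gromov's chain inequality
\begin{equation}\label{eq:chain}
(x_0|x_m) \ge \min_{1\le i\le m}(x_{i-1}|x_i) - \delta\lceil\log_2 m\rceil.
\end{equation}
If $z$ lies on a geodesic $[x,y]$, then $(x|y)_z = 0$, so one of $(x|o)_z$ and $(o|y)_z$ is at most $\delta$. In other words,
\begin{equation}\label{eq:convex}
|z| \le \max\{|x| - d(x,z),\ |y| - d(y,z)\} + 2\delta.
\end{equation}
For a suitable $z\in[x,y]$ both terms in the maximum equal $(x|y)$, so
\begin{equation}\label{eq:segment}
(x|y) \ge d(o,[x,y]) - 2\delta.
\end{equation}

Finally, we need two classical theorems, both proved in \cite{ScW}. By Grushko's theorem, a $k$-generated group is a free product of finitely many freely indecomposable groups, each generated by at most $k$ elements. By Stallings' theorem \cite{St}, a finitely generated torsion-free group with more than one end is infinite cyclic or a non-trivial free product.

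\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec3}

Put $\delta = \log 2$ and
$$D = \delta\log_2(48k) > 5\delta.$$
Let $H$ be a $k$-generated group of isometries of $\Hy^n$ with minimal displacement at least $10D$. A \emph{broken geodesic} with vertices $x_0,\dots,x_m$ is a concatenation of geodesic segments $[x_{i-1},x_i]$. Its \emph{corners} are $x_1,\dots,x_{m-1}$.

\begin{lemma}\label{lem:path}
Let $\alpha$ be a broken geodesic from $x$ to $y$ whose segments have length at most $6D$ and whose corners lie in at most $2k-2$ orbits of $H$. Then for every base point $o$,
$$(x|y) \ge d(o,\alpha) - D.$$
\end{lemma}

\begin{proof}
We use induction on the number of segments, the case of a single point being trivial. If two corners coincide, we cut out the loop between them and apply the induction hypothesis. So assume that the corners are distinct. Put $t = d(o,\alpha)$, and call a corner $v$ \emph{near} if $|v| < t+4D$.

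If $v$ and $w$ are near corners, the induction hypothesis for the subpath between them gives $(v|w) \ge t-D$. Therefore
$$d(v,w) = |v|+|w|-2(v|w) < 10D.$$
So distinct near corners lie in distinct orbits, and there are at most $2k-2$ of them.

Cut $\alpha$ at the near corners into at most $2k-1$ pieces. A piece which is not a single segment consists of a first segment, a middle part $\alpha'$ (possibly a point), and a last segment. All vertices of $\alpha'$ are corners of $\alpha$ which are not near, and every point of $\alpha'$ is within $3D$ of a vertex. Hence $d(o,\alpha') \ge t+D$, and by induction the endpoints of $\alpha'$ have Gromov product at least $t$. By \eqref{eq:segment}, the endpoints of any single segment of $\alpha$ have product at least $t-2\delta$. We have thus joined $x$ to $y$ by a chain of fewer than $6k$ steps, each with product at least $t-2\delta$. By \eqref{eq:chain},
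\[
(x|y) \ge t - 2\delta - \delta\,(1+\log_2(6k)) = t-D. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The group $H$ is discrete, and it is torsion-free because isometries of finite order have fixed points. By Grushko's theorem it suffices to show that if $H$ is freely indecomposable, then it is cyclic. Suppose that $H$ is freely indecomposable and not cyclic. By Stallings' theorem it has one end.

By a \emph{carrier graph} we mean a connected graph $Y$ (loops and multiple edges are allowed) together with
\begin{itemize}
\item a free action of $H$ such that $Y/H$ is a finite graph with first Betti number at most $k$;
\item an equivariant map $Y\to\Hy^n$ which takes each edge at constant speed to a geodesic segment, possibly of length zero.
\end{itemize}
A Cayley graph for $k$ generators of $H$ provides an example. Lengths, distances and Gromov products of objects in $Y$ will always refer to their images in $\Hy^n$. The \emph{length} of $Y$ is the sum of the lengths of its edges, one from each orbit. Let $\lambda$ be the infimum of the lengths of carrier graphs. Among those of length less than $\lambda+\delta$, fix $Y$ with the fewest orbits of edges.

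\medskip
{\noindent\bf Claim 1:} Every edge of $Y$ lies on an embedded cycle, and $Y$ has at most $2k-2$ orbits of vertices.
\medskip

Suppose that an edge $e$ lies on no embedded cycle. Collapsing all edges outside the orbit of $e$ gives a tree, on which $H$ acts with trivial edge stabilizers and one orbit of edges. So $H = A*B$ or $H = A*\Z$, where $A$ and $B$ are vertex stabilizers. Since $H$ is freely indecomposable and not cyclic, it fixes a vertex of the tree. The subgraph collapsed to this vertex is a carrier graph which is no longer than $Y$ and has fewer orbits of edges, a contradiction.

In particular, there are no vertices of valence $1$. The graph $Y/H$ is not a circle, since its fundamental group surjects onto $H$. So a vertex of valence $2$ in $Y/H$ would lie on two different edges. We could merge these and straighten the result, again contradicting the choice of $Y$. Thus all valences are at least $3$, and $k-1 \ge -\chi(Y/H) \ge V/2$, where $V$ is the number of vertices of $Y/H$.

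\medskip
{\noindent\bf Claim 2:} Every edge of $Y$ has length at most $6D$.
\medskip

Call an edge \emph{long} if its length exceeds $6D$, and \emph{short} otherwise. If there is a long edge, take an embedded cycle $\sigma$ containing it. Fix any base point $o$. Among the endpoints of the long edges of $\sigma$, choose $u$ with $|u|$ maximal, and let $e$ be a long edge of $\sigma$ ending at $u$. Follow $\sigma$ from $u$ in the direction away from $e$, until it first enters a long edge $e'$, at a vertex $u'$. We allow $u'=u$ or $e'=e$. Let $x\in e$ and $x'\in e'$ be the points at distance $3D$ from $u$ and $u'$, respectively. Then $[x,u]$, the short edges just traversed, and $[u',x']$ form an embedded arc in $Y$.

By \eqref{eq:convex} and the choice of $u$, both $|x|$ and $|x'|$ are at most
$$r = |u| - 3D + 2\delta < |u|.$$
Move from $u$ along the arc in both directions until the distance to $o$ first equals $r$. This happens at a point $a\in[x,u]$ on one side and at a point $b$ on the other. The subarc $\alpha$ from $a$ to $b$ satisfies the hypotheses of Lemma~\ref{lem:path}, and $d(o,\alpha) = r$. So $(a|b) \ge r-D$, and we obtain
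\begin{equation}\label{eq:shortcut}
d(a,b) \le 2D, \qquad\text{whereas}\qquad d(a,u) \ge |u|-r = 3D-2\delta.
\end{equation}

Subdivide $Y$ at the orbits of $a$ and $b$, delete the orbit of the open segment $(a,u)\subset e$, and add an orbit of geodesic edges joining $ga$ to $gb$, $g\in H$. This does not change the Euler characteristic of the quotient. To see that the new graph is connected, it is enough to check that the part $\beta$ of $\alpha$ from $u$ to $b$ survives, since $\beta$ and the new edge then join $u$ to $a$.

The arc $\beta$ misses $(a,u)$ because $\alpha$ is embedded. Translates of $(a,u)$ lie in the interiors of long edges, so they can meet $\beta$ only if $b\in[u',x']$, and only in the segment $[u',b]$. In that case every point of $[a,u]$ is within $3D+2D+3D < 10D$ of every point of $[u',b]$. The displacement bound shows that no non-trivial translate of $(a,u)$ meets $[u',b]$.

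So the new graph is a carrier graph. By \eqref{eq:shortcut} it is shorter than $Y$ by at least $D-2\delta>\delta$. This contradicts the definition of $\lambda$.

\medskip
{\noindent\bf Claim 3:} The graph $Y$ has more than one end.
\medskip

Take $g\in H\setminus\{1\}$. Its displacement is bounded away from zero, so it has an axis, which it translates by some $\tau>0$. Put $o$ on this axis and let $v$ be a vertex of $Y$. For $j\ge1$ we have $|g^{\pm j}v| \le j\tau+|v|$ and $d(g^{-j}v,g^jv) \ge 2j\tau$, hence $(g^{-j}v\,|\,g^jv) \le |v|$. By Claims~1 and~2, Lemma~\ref{lem:path} applies to every edge path in $Y$. So every edge path from $g^{-j}v$ to $g^jv$ meets the closed ball of radius $|v|+D$ about $o$. As $H$ is discrete, only finitely many edges meet this ball. This finite set of edges separates $g^{-j}v$ from $g^jv$ for all $j$, and both sequences leave every finite subgraph. The claim follows.

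\medskip

The group $H$ acts freely and cocompactly on $Y$, so it has the same number of ends as $Y$. This contradiction proves the first assertion. The second follows because, for a closed hyperbolic manifold $M$, every subgroup of $\pi_1(M)$ has minimal displacement at least $\sys_1(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take the tower of Lemma~\ref{lem:tower}. Its volumes, and hence its systoles, tend to infinity. Since $e^{1/10} > 1.1$, Theorem~\ref{thm2} gives
\begin{equation}\label{eq:final}
\Nfr(\pi_1(M_i)) \ge 1.1^{\,\sys_1(M_i)} \ge \vol(M_i)^{c\log 1.1}
\end{equation}
for all large $i$. Discard the other terms and put $C = c\log 1.1$.
\end{proof}

\begin{rmk}
The first inequality in \eqref{eq:final} also proves Theorem~2 of \cite{BD}, with $\varepsilon = 0.1$. For the towers considered there, \cite{BD} obtains the better exponent $\frac12-o(1)$ in place of our $\frac1{10}$. We do not treat the variant of that theorem for manifolds with cusps.
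\end{rmk}

\section{Generalization to hyperbolic spaces and a uniform exponent}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $H$ be the group, and again put $D = \delta\log_2(48k)$, so that the minimal displacement is at least $20D$. Section~\ref{sec3} used properties of $\Hy^n$ other than $\delta$-hyperbolicity only to exclude torsion and to prove Claim~3. We replace these two steps.

Suppose that a subgroup $K<H$ has an orbit $O$ of finite diameter $\Delta$. Choose $x,y\in O$ with $d(x,y) = 2\rho \ge \Delta-\delta$, and let $z$ be the midpoint of $[x,y]$. By \eqref{eq:convex}, all points of $O$ are within $\Delta-\rho+2\delta$ of $z$, and therefore of $gz$ for every $g\in K$. Applying \eqref{eq:convex} with base point $gz$ gives $d(gz,z) \le \Delta-2\rho+4\delta \le 5\delta$, so $K$ is trivial. Thus $H$ is torsion-free and, if non-trivial, has unbounded orbits.

Now let $Y$ be as in Claims~1 and~2, and suppose that it has one end. For a vertex $v$, let $F_v$ be the set of vertices within $8D$ of $v$. It contains at most one vertex from each orbit, so it is finite. Hence there is $R$ such that any two vertices at distance more than $R$ from $v$ are joined by an edge path avoiding $F_v$. There are finitely many orbits of vertices, so one $R$ serves for all $v$.

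Choose vertices $x,y$ with $d(x,y) > 2R+8D$, and let $o$ be the midpoint of $[x,y]$. Then $(x|y)=0$. By Lemma~\ref{lem:path}, every edge path from $x$ to $y$ comes within $D$ of $o$, and so has a vertex within $4D$ of $o$. Fix one such vertex $v$. Then $x$ and $y$ are at distance more than $R$ from $v$, yet every edge path between them meets $F_v$. This contradiction proves Claim~3.
\end{proof}

To make the exponent uniform we vary the prime instead of taking its powers. Counting the primes that fail is a familiar device in quantitative residual finiteness (compare \cite{BC}).

\begin{proof}[Proof of Theorem~\ref{thm4}]
Assume $\Gamma<\PSL_2(E)$, as in Lemma~\ref{lem:tower}. Lift a finite symmetric generating set to $\SL_2(E)$, and let $q$ be a positive integer which multiplies all entries of the lifts into the ring of integers $\cO_E$. For a prime ideal $\fp\nmid q$, the kernel $\Gamma(\fp)$ of $\Gamma\to\PSL_2(\cO_E/\fp)$ has index at most $\Nr(\fp)^3$. Fix $o\in\Hy^3$ and put
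$$B_r = \{\gamma\in\Gamma\setminus\{1\} \mid d(o,\gamma o) \le r+2\,\diam(M)\}.$$
As $r\to\infty$, this set has $O(e^{2r})$ elements, each of word length $O(r)$.

Let $\gamma = \pm(\gamma_{ij})\in B_r$ have word length $\ell$. One of the algebraic integers $q^\ell\gamma_{12}$, $q^\ell\gamma_{21}$, $q^\ell(\gamma_{11}-\gamma_{22})$ is non-zero. All its conjugates have modulus at most $e^{O(r)}$, so it is divisible by $O(r)$ prime ideals. These include every $\fp$ with $\gamma\in\Gamma(\fp)$. Hence $\Gamma(\fp)$ meets $B_r$ for only $O(re^{2r})$ primes. By the prime ideal theorem \cite{Lan}, the number of prime ideals of norm at most $X$ is asymptotic to $X/\log X$. So for every large $r$ there is a prime $\fp_r\nmid q$ of norm at most $e^{5r/2}$ with $\Gamma(\fp_r)\cap B_r=\emptyset$. Being normal, $\Gamma(\fp_r)$ has minimal displacement at least $r$.

Put $\Gamma_0=\Gamma$, $\Gamma_i = \Gamma_{i-1}\cap\Gamma(\fp_{r_i})$ and $M_i=\Hy^3/\Gamma_i$, choosing $r_i\ge i$ so large that $\vol(M_{i-1}) \le e^{r_i/2}$. This is a co-final tower of regular covers with $\sys_1(M_i)\ge r_i$ and $\vol(M_i)\le e^{8r_i}$ for $i\ge1$. By Theorem~\ref{thm2}, for all large $i$,
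\[
\Nfr(\pi_1(M_i)) \ge \big\lfloor\tfrac1{48}\,e^{r_i/10}\big\rfloor \ge e^{8r_i/100} \ge \vol(M_i)^{1/100}. \qedhere
\]
\end{proof}

\end{document}
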